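# Universal logarithmic relaxation at the extinction threshold in a fluctuating environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time critical behavior of the discrete-time contact process with strong temporal disorder, in every dimension $d$. The theory of infinite-noise criticality predicts that the average critical density decays to zero as $1/\ln t$. We prove that it instead approaches a positive limit, according to $\rho(t)/\rho(\infty)=1+[A_d+o(1)]/\ln t$. The amplitude $A_d=2\int_0^\infty e^{-s^d}ds$ does not depend on the microscopic parameters. The proof uses a real-time renormalization group that retains all spatial fluctuations.

## Introduction

A population spreading through space can be driven to extinction by unfavorable conditions. In a constant environment, this transition generically belongs to the directed percolation class [1]. Noise that acts on all sites at once is a relevant perturbation [2]. Early numerical work found exponents that vary with the noise strength [3], as well as power-law lifetimes in the active phase [4].

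Vojta and Hoyos [5] approached the problem with a real-time renormalization group (RG) that treats spatial fluctuations approximately. They obtained a Kosterlitz–Thouless flow. From it they inferred that the critical density decays as $1/\ln t$ and that its distribution broadens without limit. They left open whether the theory holds asymptotically. The simulations of Ref. [6] support these predictions, whereas recent simulations of related models report conventional power laws [7]. Rigorous work has addressed survival, when unfavorable periods are sufficiently rare [8] or are critical [9].

In this Letter, we find the exact critical relaxation law at strong disorder. The average density $\rho(t)$ of an initially full lattice and the average survival probability $P_s(t)$ of a single seed have positive limits, and

$$\frac{\rho(t)}{\rho(\infty)},\ \frac{P_s(t)}{P_s(\infty)}=1+\frac{A_d+o(1)}{\ln t},\qquad A_d=2\int_0^\infty e^{-s^d}\,ds. \tag{1}$$

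In particular, $A_1=2$ and $A_2=\sqrt\pi$. The jump resembles that of inverse-square percolation [10], and the universal correction resembles that of the XY stiffness [11].

Our decimation scheme builds on Ref. [5] and on the clustering of bad layers in Ref. [8]. It leads to the coalescence equation of Derrida and Retaux [12], whose scaling solutions were studied in Ref. [13]. The use of a third moment comes from work on their recursive model [14], for which the order of the critical decay was recently established [15]. We also use the link between such equations and Schrödinger operators [16], and standard restart and subadditivity arguments [17,18].

We first define the model and the RG, and derive a flow equation with bounded errors. This locates the critical point. We then show that the errors vanish at long times, solve the limiting flow, and compute $P_s(t)$.

## Contact process

We work on $\mathbb Z^d$ with the maximum norm. In time step $n$, each site is independently open with probability $p_n$. A site is infected at time $n$ if it is open and lies within distance 1 of a site infected at time $n-1$. The $p_n$ are independent. They equal $b^{-d}$ with probability $q$ (letter $-$) and $p_+$ otherwise (letter $+$).

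**Theorem.** *For every $d\ge1$ there is $b_0$ such that the following holds for $b\ge b_0$ and $1-1/b\le p_+\le1$. There is $q_c\in(0,1)$ such that $P_s(\infty)>0$ exactly when $q\le q_c$, and eq. (1) holds at $q=q_c$.*

Time reversal gives $\rho(t+1)=\langle p\rangle P_s(t)$, where $\langle\cdot\rangle$ is the disorder average. It thus suffices to study $P_s$.

We fix a small absolute constant $\gamma$, then a small $\varepsilon=\varepsilon(d)$, and finally take $b$ large. Constants $C$ do not depend on $b$, $q$ or the RG level. The constants in $O(\gamma)$ are absolute, and those in $O(\varepsilon)$ depend only on $d$.

A finite piece of the environment is a word $w$, with duration $|w|$ and probability $W(w)$. For fixed $w$, let $\Phi_w(U)$ be minus the logarithm of the probability that an initial set $U$ dies during $w$. By the Harris inequality, $\Phi_w$ is subadditive. It is additive for sets more than $2|w|$ apart. It therefore has a limit $\sigma(w)$ per site, and a box $\Lambda$ of side $n$ obeys

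$$\sigma n^d\le\Phi_w(\Lambda)\le\sigma\,(n+2|w|)^d. \tag{2}$$

Extending a word cannot increase $\sigma$. We define the *strength* of $w$ as $a(w)=\max(\sigma^{-1/d},|w|)$.

Call a box *dense* if more than half of its sites are infected. A dense box of side $n\ge a(w)$ survives $w$ with probability at least $2^{-d-2}$. Indeed, if $U\subset\Lambda$ and some site of $\Lambda$ survives, then at least $|U|$ of the translates of $U$ by vectors in $\Lambda-\Lambda$ survive. Taking expectations and using (2) gives the claim.

## Real-time renormalization group

Starting from $L_{-1}=\lceil(\ln b)^\gamma\rceil$, define

$$\Gamma_k=\ln(bL_k),\qquad m_k=\lceil\Gamma_k^\gamma\rceil,\qquad L_{k+1}=m_k^3L_k,$$

$$h_k=\Gamma_{k+1}-\Gamma_k,\qquad r_k=L_{k-1},\qquad \Theta_k=m_{k-1}^2r_k .$$

Thus $r_k\ll\Theta_k\ll L_k$. We drop the index $k$ when it is clear. A quantity is *negligible* if it is at most $\Gamma^Ce^{-m/C}$. For large $b$, this is less than $\Gamma^{-10}$.

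At each level, the environment is an alternating sequence of *gaps* and *barriers*. A level-0 gap $g$ is a run of at least $L_0$ letters $+$, with *usable length* $\ell(g)=|g|$. The words between maximal such runs are the level-0 barriers. Round $k$ of the RG has two parts.

1. Barriers with $a\le r_k$ are *weak*, and the others are *strong*. Each maximal string $g_0c_1g_1\cdots c_ng_n$ of gaps and weak barriers forms a *pregap*, with $\ell=\sum_i\ell(g_i)-n\Theta_k$.
2. Pregaps with $\ell\ge L_{k+1}$ become the gaps of level $k+1$. The others are *short*. Maximal chains $c_1g_1\cdots g_{n-1}c_n$ of strong barriers and short pregaps become the barriers of level $k+1$. A chain with $n\ge2$ is *new*.

Strengths are always the exact quantities defined by (2), so no approximation is carried from one round to the next.

Extending a pregap cannot reduce $\ell$, because $L_k>\Theta_k$. By induction, the construction is therefore local. Wherever an alternating level-$k$ word $gc\cdots g'$ occurs, it agrees with the decomposition of the whole environment, except that its outer gaps may be extended.

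Let $\mathcal C_k$ be the set of possible level-$k$ barrier words, and let $n_k=\sum_{\mathcal C_k}W(c)$. With $\beta(c)=\max[0,\ln(a(c)/L_k)]$, our main object is the measure

$$f_k=\tfrac12\sum_{c\in\mathcal C_k}W(c)\,a(c)\,\delta_{\beta(c)}. \tag{3}$$

We write $M_n$ for its $n$th moment and $G=M_0$.

## Ballistic spreading

We first show that every gap transmits the infection. In this section the environment is fixed.

When a weak barrier enters a pregap in round $j$, *reserve* its time steps and the first $\Theta_j$ unreserved steps of the following gap. Let $\ell_k(I)$ count the steps of an interval $I$ not reserved in rounds $j<k$.

A time is *$k$-clear to the right* if, for every $j<k$, it lies in a level-$j$ gap whose part to its right has $\ell_j\ge L_j/4$. Clearness to the left is analogous. A *$k$-stretch* is an interval in a level-$k$ gap, or in a pregap of round $k-1$, whose ends are $k$-clear toward the inside. Whole gaps and pregaps are stretches.

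Every subinterval with $\ell_k\ge r_k$ contains a time that is $k$-clear on both sides. To see this, trim usable length $L_{k-1}/4$ from both ends of each level-$(k-1)$ gap. Some trimmed gap meets the subinterval in a part with $\ell_{k-1}\ge L_{k-1}/5$, and we iterate.

The *guide* for a displacement $z$ is the trajectory that covers $z$ at constant speed during the unreserved steps. Put $T_k=\Gamma_k^2L_k$, $\Theta_{-1}=1$, $v_0=1$ and $v_{k+1}=v_k-\Theta_k/T_k$. All $v_k$ exceed $1-\varepsilon$. For a $k$-stretch with $\ell=\ell_k\le T_k$, we claim:

**(a)** If $|z|\le v_k\ell-10\Theta_{k-1}$, then with probability at least $1-\varepsilon$ an open path leads from $0$ to $z$ within distance $10\Theta_{k-1}$ of the guide.

**(b)** If $|z|\le v_k\ell-3r_k$, then a dense box of side $r_k$ makes its translate by $z$ dense, except with negligible probability. The paths stay within $3r_k$ of the guide.

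For $k=0$, statement (a) follows by considering a single path.

To deduce (b) from (a), fix a displacement $z'$. The failures of (a) at starting points more than $21\Theta_{k-1}$ apart are independent. Split the starting box into residue classes accordingly, each with at least $m/C$ points. Hoeffding's exponential moment bound holds for each class. By convexity, it holds for the average over classes and over $z'$. Except with negligible probability, the fraction of unconnected pairs of sites in the two boxes is thus at most $2^{d+1}\varepsilon<1/4$. This implies (b).

Next, let $J$ lie in a pregap of round $k$, with $\ell_{k+1}(J)\le T_{k+1}$ and ends $k$-clear toward the inside. Suppose that the weak barriers cut $J$ into portions with $\ell_k\ge2\Theta_k$.

**(c)** Statement (b) holds for $J$ whenever $|z|\le v_{k+1}\ell_{k+1}(J)-\Theta_k$, with paths within $5\Theta_k$ of the guide.

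Give a portion of usable length $\ell$ a share of $z$ proportional to $\ell-\Theta_k$. Cut it into at least two $k$-stretches, with usable lengths between $\min(\ell,T_k)/4$ and $T_k$, and divide its share proportionally. In each piece, the displacement then falls short of $v_k\ell_k$ by at least $\Theta_k/8\gg m r_k$.

Use $m$ parallel lanes, spaced $20r_k$ apart. By (b), one dense lane at the start of a piece makes all lanes dense at its end. In a piece following a barrier, we argue as follows. Each lane survives the barrier with probability at least $2^{-d-2}$. By (a) and Markov's inequality, a survivor makes its lane dense again with probability at least $1-2\varepsilon$. The lanes are independent, so one succeeds except with negligible probability. The number of pieces is polynomial in $\Gamma$, which proves (c).

Finally, we prove (a) at level $k+1$. Except with probability $(\ln b)^C/b$, the origin fills a box of side $r_0$ in the first $2r_0$ steps. Follow these steps by consecutive intervals $J_0,\dots,J_{k-1}$. Choose $J_j$ with $\ell_{j+1}\in[4r_{j+1},6r_{j+1}]$, ending at a time that is $(j+1)$-clear on both sides.

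By (c), a dense $r_j$-box makes every tile of the surrounding $r_{j+1}$-box dense during $J_j$. The resulting $r_k$-box is carried to $z$, again by (c). At the far end we descend through the scales, since a dense box contains a dense tile. The last $2r_0$ steps connect to $z$ itself. The total failure probability is at most $(\ln b)^C/b+C\sum_j\Gamma_j^{-10}<\varepsilon$. This completes the induction.

## Flow equation

To control errors, give a level-$k$ barrier the *mass*

$$W(c)\,a(c)\,e^{|c|/L_k}\,(1+\beta/\Gamma_k)^4 .$$

For a fixed word, the mass decreases with $k$. Let $K_k$ be the total mass. In this section, we assume that

$$K_j\le\Gamma_j^{\gamma-1} \tag{4}$$

at all levels up to the current one.

We show inductively that the new barriers at level $j$ have mass at most $\Gamma_j^{-2+O(\gamma)}$. At level 0, regard all barriers other than the single letter $-$ as new. There are at most $L_0^{n-1}$ barriers with $n$ letters $-$, and considering vertical paths gives $a\le(2b)^n$. The bound thus holds for $q\le C/(b\ln b)$.

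Call a barrier *marginal* if $a\le\Gamma_k^6L_k$, *long* if $|c|>\max(1,L_k/\Gamma_k^4)$, and *good* if it is neither. A long barrier created at level $j<k$ has had its mass multiplied by at most $\exp[-L_k/(2\Gamma_k^4L_j)]$. Long barriers therefore have total mass at most $\Gamma^{-2+O(\gamma)}$.

Let $y_k$ be $L_{k+3}n_k$ plus the marginal mass. Every level-$k$ barrier has $a\ge L_k/m^6$, and a word remains marginal for only $O(1/\gamma)$ rounds. While $\Gamma$ doubles, each word thus contributes at most $\Gamma^{O(\gamma)}$ times its initial mass to $\sum y_j$. Summing over such ranges, up to the current level, gives

$$\sum_{j\ge i}y_j\le\Gamma_i^{-1+O(\gamma)}. \tag{5}$$

*Statistics of pregaps.* Consider disjoint occurrences of barrier words of levels $j\le k$ that start in a given interval of length $x$. Let $D$ be the largest possible sum of their costs $\Theta_j$. Expanding over disjoint occurrences, which are independent, gives

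$$\langle e^{D/\Theta_k}\rangle\le\Big(1+2\sum_{j\le k}n_j\Theta_j/\Theta_k\Big)^x .$$

Call the interval *slow* if $D\ge\varepsilon x/4$. By (5), this has probability at most $e^{-\varepsilon x/(8\Theta_k)}$. A pregap that is not slow has $\ell\ge(1-\varepsilon)x$. It follows that

$$\sum_{g\ \rm short}W(g)\,e^{3|g|/L_{k+1}}\le CL_{k+1}, \tag{6}$$

and slow pregaps contribute a negligible multiple of $L_{k+1}$ to this sum.

Let $F_k^+$ be the event that the environment after a given time begins with a level-$k$ gap, and let $F_k^-$ be its mirror image. On $F_k^+\setminus F_{k+1}^+$, the environment begins with a short pregap followed by a barrier. This has probability at most $CL_{k+1}n_k$. Hence $F_k^\pm$ have probability at least $1-\varepsilon$.

Now take a random word of length $x\in[2L_k,2L_{k+1}]$. If it is a pregap of round $k$, then $F_k^+$ holds at its left end and $F_k^-$ at its right end. The converse holds unless the word is slow or contains a level-$k$ barrier. Indeed, in every earlier round, these events prevent its first and last pregaps from being short. If it consists of one pregap, that pregap is not short because the word is not slow. The exceptions have probability at most $y_k+\Gamma^{-10}$.

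*Merging barriers.* Consider a chain $w=c_1g_1\cdots c_n$, with $a_i=a(c_i)$ and $\ell_i=\ell(g_i)$. Let $R_w(s)$ be the probability that a box of side $s$ survives $w$. Given a survivor of $c_i$, select a nearby site that survives $c_{i+1}$ and join the two by (a). This gives

$$R_w(s)\ge R_{c_1}(s)\prod_{i<n}(1-\varepsilon)\,R_{c_{i+1}}\big(2(1-2\varepsilon)\ell_i\big). \tag{7}$$

Taking $s=\lceil a_1\rceil$ and using (2), we find

$$a(w)\le C(a_1+|w|)\prod_{i\ge2}(Ca_i/r_k).$$

The factors polynomial in $|w|/L_{k+1}$ can be absorbed into $e^{3|w|/L_{k+1}}$, and $3/L_{k+1}<1/L_k$. By (6), chains of $n$ barriers therefore have mass at most $(\Gamma^{O(\gamma)}K_k)^n$. This proves the bound on new barriers at level $k+1$.

The same estimate applies when one constituent is restricted to be marginal or long. Apart from pairs of good barriers joined by a pregap that is not slow, all new barriers together have mass at most

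$$e_k=\Gamma^{-1+O(\gamma)}\,(y_k+\Gamma^{-2}). \tag{8}$$

For a good pair, write $x=|g|$ and $\sigma_i=\sigma(c_i)$. Equation (7) with $s\approx\Gamma L_k$ gives $\sigma(w)\ge[1-O(\varepsilon)]\sigma_1\sigma_2(2x)^d$.

For the opposite bound, tile space by boxes of side $s\approx\sqrt{xL_k}$. A box can survive $w$ only if it survives $c_1$ and one of the $(2x/s+O(1))^d$ boxes within reach survives $c_2$. By (2), $\sigma(w)\le[1+O(\sqrt{L_k/x})]\sigma_1\sigma_2(2x)^d$.

Thus $a(w)\approx a_1a_2/(2x)$, and $\beta(w)=\beta_1+\beta_2+O(h)$. Since $h$ is large, summing over $g$ yields

$$\sum_gW(g)\,\frac{a(w)}2=[1+O(\varepsilon)]\,h\,\frac{a_1}2\,\frac{a_2}2 . \tag{9}$$

Every strong word of $\mathcal C_k$ also belongs to $\mathcal C_{k+1}$, with exactly the same weight in (3). Let $\varphi(\beta)=\chi(\beta/\Gamma)$, where $\chi(0)=0$ and $\chi,\chi',\chi''$ grow at most like a fourth power. We have proved

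$$\int\varphi\,d(f_{k+1}-f_k)=h\Big[-\int\varphi'\,df_k+\int\big(\varphi+O(\varepsilon)|\varphi|\big)\,d(f_k*f_k)\Big]+O(e_k). \tag{10}$$

This is a controlled version of $\partial_\Gamma f=\partial_\beta f+f*f$. The total weight $B_k$ of the new barriers in $f_{k+1}$ satisfies

$$B_k=[1+O(\varepsilon)]\,hG_k^2+O(e_k),\qquad G_{k+1}\le G_k+B_k. \tag{11}$$

## Critical point

Let $qb\ln b$ range over $[0.9,90]$. Initially, $M_1\approx\frac12qb\ln b$ and $M_n\asymp\Gamma_0^{n-1}$, where $\asymp$ denotes equality up to bounded factors. We follow the flow until $M_1$ leaves the interval $[0.49,30]$.

We first verify (4). As long as (4) holds, Hölder's inequality gives $M_n\ge\Gamma^{n-1-O(\gamma)}$ for $n\le4$. The errors $e_k$ and the discretization errors then multiply each moment by factors $1+\eta_k$, with $\sum|\eta_k|\le\Gamma_0^{-1/2}$. Up to these factors, eq. (10) gives

$$\dot M_1=G\,[\,2M_1(1+O(\varepsilon))-1\,],\qquad \dot M_3\ge1.8\,GM_3,\qquad \dot M_4\le2.1\,GM_4+CM_3 . \tag{12}$$

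Here a dot denotes the increment divided by $h$. We used $M_1M_2\le GM_3$ and $M_2^2\le M_1M_3$.

Hölder's inequality also gives $G\ge M_3^{-1/2}/C$. The ratio $X=M_4/M_3^{3/2}$ therefore obeys $\dot X\le M_3^{-1/2}(C-X/C)$ and stays bounded. It also follows that $M_3^{1/2}$ grows at least linearly in $\Gamma$. On the other hand, $M_4^2/M_3^{5/2}$ grows at a rate of at most $CX$, and it exceeds $M_3^{1/2}/C$. Hence $M_3\asymp\Gamma^2$ and $M_4\asymp\Gamma^3$.

By (12), $\sum h_jG_j$ is now bounded over each range in which $\Gamma$ doubles. Reading (11) backward gives $G_j\ge[C(1/G_k+\Gamma_k-\Gamma_j)]^{-1}$ for $j\le k$. Inserting this in the sum, and using $G_0\le C/\Gamma_0$ if the range reaches level 0, gives $G_k\le C/\Gamma_k$. We conclude that

$$M_n\asymp\Gamma^{n-1},\qquad 0\le n\le4. \tag{13}$$

In particular $K_k\le C/\Gamma_k$. This propagates (4) up to and including the level at which $M_1$ exits.

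*An upward exit implies extinction.* Suppose that $M_1>30$ at level $k$. Divide time into blocks of length $L=2L_k$. At most one level-$k$ barrier starts in the first half of a block. By locality, it equals $c$ with probability $L_kW(c)\,\mathrm P(F_k^+)\mathrm P(F_k^-)$.

Keep only barriers with $|c|\le L_k$ and $a\ge L$. By stochastic domination and truncation, there are independent, identically distributed, bounded variables $Z_i\le\sigma(\text{block }i)^{-1/d}/L$ with

$$\langle Z\rangle\le G,\qquad\langle Z\ln^+Z\rangle\ge15 .$$

From a given block, advance by the smallest $\Delta\ge1$ for which the block reached has $Z\ge\Delta$. Put $Y=Z/(9\Delta)$, or $Y=0$ if there is no such block, and repeat. Summing over $\Delta$ gives

$$\langle Y\rangle\ge(1-G)\,\langle Z\ln^+Z\rangle/9>1 .$$

Hence $\langle Y^\theta\rangle>1$ for some $\theta<1$. Tilting by $Y^\theta$ and using the law of large numbers, we find $\lambda>0$ with $\mathrm P(Y_1\cdots Y_n\ge e^{\lambda n})\ge e^{-\theta\lambda n}$ for large $n$.

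Fix $1<\theta'<1/\theta$. With probability tending to one, one of $T/O(\ln T)$ disjoint trials before time $T$ achieves $\prod Y_i\ge T^{\theta'}$. By (2) and a union bound over boxes, a box of side $L$ survives this trial with probability at most $\prod Y_i^{-d}$. The infection occupies at most $CT^d$ boxes, so it dies out.

*The critical trajectory.* Up to the exit, $M_1$ is continuous in $q$ at each level, since (4) controls the sum over words uniformly. By (12), a trajectory that reaches $M_1\le0.495$ cannot exit upward, and one that reaches $M_1\ge29$ cannot exit downward. The two kinds of exit therefore occur on disjoint open sets of $q$. These contain the upper and lower ends of our range, respectively.

Let $q_c$ be the infimum of those $q$ above which every trajectory in the range exits upward. Its own trajectory never exits. At $q_c$, the events $F^\pm=\bigcap_kF_k^\pm$ thus have probability at least $1-\varepsilon$, and (a) gives $P_s(\infty)\ge(1-\varepsilon)^2$. By monotonicity, survival occurs exactly for $q\le q_c$. From now on, $q=q_c$.

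## Asymptotic shape

To obtain an exact amplitude, we must replace $O(\varepsilon)$ in (10) by $o(1)$. This requires the precise volume of a growing cluster.

Call an interval *$k$-regular* if it lies in a level-$k$ gap and every subinterval of length $x\ge L_k$ has $\ell_k\ge3x/4$. Consider an interval of length at most $L_{k+3}/2$, and apply the estimate for slow intervals to blocks of length about $L_k/10$. Except with negligible probability, all its parts outside level-$k$ barriers are regular. By (4), it meets a barrier longer than $mL_k$ only with negligible probability. It is therefore regular except with probability $y_k+\Gamma_k^{-10}$.

*Restarts.* A regular interval of length $L_{k+1}/4$ contains $m$ consecutive $k$-stretches of length at least $L_k$. At the start of each, select an infected site. By (a), it produces a dense box around itself with conditional probability at least $1/2$. As long as sites are available, some attempt succeeds except with probability $2^{-m}$. The same argument applies to the backward cluster of a target set.

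Combining restarts with (b) at successive levels gives

$$\Big\langle\sup_U\mathrm P(U\text{ is alive at time }N\text{ and dead at time }N')\Big\rangle\le C\sum_{j:\,L_{j+2}>N,\ L_j<N'}(y_j+\Gamma_j^{-10}). \tag{14}$$

This tends to zero as $N\to\infty$, even for $N'=\infty$.

*Gluing.* Suppose that $U$ reaches a given box of radius $s$ at time $t$, and that the same box at time $t+J$ reaches $V$. Assume $J\ge100s$ and $L_{k+1}\le J/100<L_{k+2}$. If $[t-L_{k+1},t+J+L_{k+1}]$ is $k$-regular, then $U$ reaches $V$ except with negligible probability.

To prove this, make forward attempts before $t$ and backward attempts after $t+J$, always near the box. Stop each series at its first success. Statement (b) transports the forward dense box onto the backward one through unexplored layers. Two sets that each fill more than half of a box intersect.

*Limiting speed.* Fix a vector $e$ with $\sum|e_i|=1$. Start from the box $\Lambda_n$ of radius $n/(\ln n)^3$. Let $H_n$ be the maximum of $e\cdot z$ over infected sites at time $n$, or $-2n$ if there are none. Put

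$$\delta(n)=(\ln n)^{-2}+\sum_{j:\ n/(\ln n)^4\le L_j\le n}y_j .$$

By (5), the maxima of $\delta$ over dyadic ranges are summable.

The box $\Lambda_n$ dies by time $n$ with probability at most $C\delta(n)$. Indeed, choose $j$ so that its radius lies between $L_{j+1}$ and $L_{j+2}$. On a regular interval, it contains the descendants of a full $r_j$-box placed at a clear time in $[-L_j,0]$. Then (b) and (14) apply.

For $n/2\le n'\le2n$, use the gluing construction with $J=n/(\ln n)^2$. Make the forward attempts just before time $n'-J$, each from a site maximizing $e\cdot z$. At time $n'$, center a copy of $\Lambda_n$ at the first successful site. Make the backward attempts near this site, for the target $\{e\cdot z\ge\xi\}$. For every $\xi$, this gives

$$\mathrm P(H_{n'+n}\ge\xi)\ge\mathrm P(H_{n'}+\tilde H_n\ge\xi+CJ)-C\delta(n),$$

where $\tilde H_n$ is an independent copy of $H_n$ and the probabilities include the disorder average.

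We now use the de Bruijn–Erdős theorem [19]. It states that $x_n/n$ has a limit if $x_{n+n'}\le x_n+x_{n'}+\omega(n+n')$ for $n/2\le n'\le2n$, where $\omega$ is positive and increasing and $\sum\omega(n)/n^2<\infty$.

It applies to the mean of $2n-H_n$, with $\omega(n)$ of order $\max_{i\le n}i\delta(i)$. Let $x_*$ be the limit. Apply the same inequality to second moments, with $|n'-n|\le1$. The upper limit $s_*$ of the mean of $(2-H_n/n)^2$ then satisfies $s_*\le(s_*+x_*^2)/2$. Hence $H_n/n$ converges in probability.

The limits form the support function of a convex body $S$, which has nonempty interior by (b). Define $v$ by $v^d=\mathrm{vol}\,S$. Consider $x$ time steps, and let $x,N\to\infty$ with $N=o(x)$ and $z/x\to u$.

**(d)** If $u\notin S$, the probability that $\Lambda_x$ reaches $z+\Lambda_x$ tends to zero.

**(e)** Let $u$ be interior to $S$. Consider the probability that $U$ survives $N$ steps and $V$ is reached from time $x-N$, but $U$ does not reach $V$. The disorder average of its supremum over $U\subset\Lambda_x$ and $V\subset z+\Lambda_x$ tends to zero.

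Statement (d) follows from a separating hyperplane. For (e), write $u$ as a convex combination of exposed points $u_i$ of $S$. In the direction exposing $u_i$, the maximizing site lies within $o(n)$ of $nu_i$ with probability tending to one. Glue such segments together, with intervals $J=o(x)$ between them. By (14) and its time reversal, $U$ and $V$ survive long enough to be glued to the two ends.

## Scaling limit

A second correction arises because the few survivors of a barrier may die shortly afterward. Let $\Gamma\to\infty$ now denote a reference scale, and put $N=\lfloor\Gamma\rfloor$. Let $\hat c$ be the word $c$ together with $N$ random letters on either side. Define

$$\bar a(c)=v^{-1}\big\langle\mathbf 1_{F^-\cap F^+}\,a(\hat c)\big\rangle , \tag{15}$$

where $F^-$ and $F^+$ refer to the environments before and after $c$. By (a), $a(\hat c)\asymp a(c)$ on these events whenever $a(c)\ge N$.

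Replace $a/2$ by $\bar a$ in (3), and mark the resulting quantities with a bar. The bounds (8) and (13) persist. For good pairs and $2L_k\le x<L_{k+1}$, with $\Gamma_k/\Gamma$ bounded below, we claim that

$$\sum_{|g|=x}W(g)\,\bar a(c_1gc_2)=[1+o(1)]\,\bar a(c_1)\,\bar a(c_2)/x . \tag{16}$$

Write $w=c_1gc_2$. Tile space by boxes of side $s=x/[10(\ln x)^3]$, which is much larger than $|\hat c_i|$. The union bound used for (9), combined with (d), gives

$$\sigma(\hat w)\le[1+o(1)]\,\sigma(\hat c_1)\,\sigma(\hat c_2)\,(vx)^d$$

in probability over $g$.

For the reverse bound, start from a box of side $n=\Gamma_kL_k$. Require a crossing of $\hat c_1$, and a crossing of $\hat c_2$ at a relative position in $(1-\eta)xS$. By (2), this has probability at least $[1-o(1)]\,n^d\sigma(\hat c_1)\sigma(\hat c_2)[(1-\eta)vx]^d$.

Condition on the open sites within $c_1$ and $c_2$, and apply (e) to their exit and entrance sets in each pair of boxes. Such a pair is occupied with probability at most $C\sigma_1\sigma_2s^{2d}$. The probability of a failed connection is therefore $o(1)\,n^d\sigma_1\sigma_2x^d$. Letting $\eta\to0$ proves the matching bound.

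Up to probability $o(1)$, a word of length $x$ is a pregap exactly when $F^+$ and $F^-$ hold at its ends. These events can be approximated by events depending on its first and last $N$ letters. The averages over the two ends thus factorize. Exceptional pregaps contribute a relative amount $o(1)$, by (6) and (7). This proves (16), and hence (10) and (11) for the barred quantities with $o(1)$ in place of $O(\varepsilon)$.

Set $s=\Gamma_k/\Gamma$, measure $\beta$ in units of $\Gamma$, and multiply $\bar f_k$ by $\Gamma$. For this rescaled measure and $\mathrm{Re}\,p\ge0$, let $E(p,s)$ be the integral of $1-e^{-p\beta}$.

By (10) and (13), $E$ and the first three moments converge locally uniformly on $s>0$ along subsequences. By (11) and Helly's theorem, we may assume that the total weight converges almost everywhere. Every limit satisfies $M_n\asymp s^{n-1}$ for $0\le n\le3$ and

$$\dot M_1=G(2M_1-1),\qquad\dot M_3=2GM_3+3(2M_1-1)M_2,$$

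$$\dot E=2GE-E^2-p\,(G-E), \tag{17}$$

where a dot now denotes $\partial_s$. Since $M_1$ is bounded and $\int^\infty G\,ds$ diverges, we must have $M_1=1/2$. Thus $\dot M_3=2GM_3$.

We show that these properties determine the solution. Put

$$\phi(p,s)=\exp\int_0^sE(p,t)\,dt,\qquad\psi=e^{-ps/2}\phi .$$

Because $|E|\le\min(2G,|p|/2)$, the function $\phi$ is analytic and polynomially bounded in the right half plane. Equation (17) becomes linear:

$$\ddot\psi=2G\dot\psi+p^2\psi/4 .$$

For imaginary $p$, the function $Q=[\psi(p)-\psi(-p)]/p^3$ solves the same equation. Taylor expansion of $E$, with the bound on the fourth moment, gives $\dot Q=M_3/3+O(s^3)$ as $s\to0$. Hence

$$Q(s)=\int_0^sM_3(t)\Big[\frac13+\frac{p^2}4\int_0^t\frac{Q(t')}{M_3(t')}\,dt'\Big]dt .$$

Iteration, with $M_3\asymp s^2$, shows that $Q$ is an entire function of $p$ of exponential type.

For large real $p$, both $Q$ and $\dot Q$ are nonnegative, and they are bounded at $s=1/p$. The logarithmic derivative of $\dot Q+pQ/2$ is at most $p/2+2G$. Thus $e^{-ps/2}Q$ is polynomially bounded on the positive real axis.

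On the imaginary axis, we have

$$\phi(-p)=e^{-ps}\phi(p)-p^3e^{-ps/2}Q(p).$$

The right side is analytic for $\mathrm{Re}\,p>0$. It is polynomially bounded there, by the Phragmén–Lindelöf theorem in each quadrant. Therefore $\phi$ extends to an entire function of polynomial growth, and so is a polynomial.

For large real $p$, the bound $E\le\min(G,p/2)$ gives $\phi\le C[M_3(s)/M_3(1/p)]^{1/2}\le Cps$. The degree is thus at most one, and $M_1=1/2$ fixes $\phi=1+ps/2$. Hence $E=p/(2+ps)$, and (17) gives $G=1/s$.

The limiting measure is therefore $2s^{-2}e^{-2\beta/s}d\beta$, along every subsequence. The one-sided bound (11) makes the convergence of $G$ locally uniform. For $\Gamma_k/\Gamma$ in any compact subset of $(0,\infty)$, we have obtained

$$\bar G_k=\frac{1+o(1)}{\Gamma_k},\qquad\bar B_k=[1+o(1)]\frac{h_k}{\Gamma_k^2}+O(e_k). \tag{18}$$

## Survival probability

Let $\tau$ be the extinction time of a single seed. We compute $\mathrm P(L_{i+1}<\tau<\infty)$ with $\Gamma=\Gamma_i\to\infty$, for levels $i$ with $y_i\le\Gamma^{-5/4}$. By (5), such a level occurs among any $\sqrt\Gamma$ consecutive ones. Since $P_s$ is monotone, these levels suffice.

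For $k\ge i$, consider extinction in the window $(L_{k+1},L_{k+2}]$. Count the level-$k$ barriers meeting $[0,2L_{k+2}]$. If there are none, extinction in the window has negligible probability. Two or more occur with probability at most $y_k^2$, up to a negligible term. By (5), these cases contribute $o(1/\Gamma)$ in total.

Suppose that there is exactly one barrier $c$, starting after step $x$. By the restart argument, only $L_{k+1}/2\le x\le L_{k+2}$ matters. If the process is alive at time $L_{k+1}/4$, then restarts and (b) make every $r_k$-box in a region of radius $x/4$ dense at time $x$.

Use independent lanes of width comparable to $\max(a,r_k)$, as in the proof of (c). Up to a negligible term, the conditional probability of extinction in the window is at most

$$C\exp[-(x/Ca)^d]. \tag{19}$$

After summation over $x$, each word thus contributes at most $CW(c)a(c)$. We may therefore discard barriers that are not good at level $i$, and later new barriers covered by (8). Together they contribute $o(1/\Gamma)$.

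Each remaining word has $|c|\le a/(\ln a)^4$. For fixed $\eta>0$, it belongs to $\mathcal C_k$ for every window near the range $\eta a\le x\le a/\eta$. By (19), positions outside this range contribute only $O(\eta)W(c)a(c)$.

For $x$ in this range, $c$ is a barrier of the environment exactly when $F_k^-$ and $F_k^+$ hold at its ends. These events may be replaced by $F^\pm$, with error $o(1)$. By (14), extinction after time $N$ but outside $\hat c$ also has probability $o(1)$.

Condition on the sites at time $x$ that survive $c$ and the next $N$ steps, and apply (d) and (e) box by box. A box of side $s=x/(\ln x)^3$ contains such a site with probability at most $C(s/a)^d$, so the errors sum to $o(1)$.

Up to this error, a process alive at time $N$ dies in $\hat c$ exactly when no crossing of $\hat c$ passes through $xS$. Survival to time $N$ is asymptotically independent of this event and of $F^\pm$. By (2), the contribution of position $x$ is

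$$W(c)\Big[P_s(\infty)\,\big\langle\mathbf 1_{F^-\cap F^+}\,e^{-(vx/a(\hat c))^d}\big\rangle+o(1)\Big].$$

Sum over $x$ and let $\eta\to0$. By (15), each word contributes

$$[1+o(1)]\,P_s(\infty)\,W(c)\,\bar a(c)\int_0^\infty e^{-s^d}ds .$$

The speed $v$ and the effects near the ends of a barrier thus enter only through $\bar a$, the same weight that appears in the flow.

Every relevant word is either present at level $i$ or created in a later round. Rounds with $\Gamma_k>s_0\Gamma$ contribute at most $C/(s_0\Gamma)$, by (11) and (13). Using (18) and then letting $s_0\to\infty$, we find

$$\bar G_i+\sum_{k\ge i}\bar B_k=\frac1\Gamma+\int_\Gamma^\infty\frac{d\Gamma'}{\Gamma'^2}+o(1/\Gamma)=\frac{2+o(1)}\Gamma .$$

Since $\Gamma/\ln t\to1$ for $t=L_{i+1}$, this gives $P_s(t)-P_s(\infty)=P_s(\infty)[A_d+o(1)]/\ln t$. The theorem is proved.

## Conclusions

At strong temporal disorder, the critical density has a positive limit and a universal logarithmic correction. The exponential distribution of logarithmic barrier strengths, which was an ansatz in Ref. [5], emerges here as the scaling limit of the measure (3), with all spatial fluctuations included.

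The physical consequences differ from those drawn in Refs. [5,6]. By ergodicity, $F^+$ occurs at some time in almost every environment, so the survival probability in a fixed environment is almost surely positive. By time reversal, $-\ln\rho$ then converges in distribution to a finite random variable. Its distribution does not broaden without limit. Moreover, (a) shows that the mean number of infected sites grown from a seed is of order $t^d$, without logarithmic factors.

Our proof covers parallel updates and sufficiently large $b$. It gives no rate for the $o(1)$ term in (1), and it does not determine the off-critical exponents. It also does not cover weak disorder or the continuous-time process, so it does not settle the interpretation of the simulations in Refs. [3,6,7]. Equation (1) does supply a test for such systems. If they share this critical behavior, their critical density plotted against $1/\ln t$ must approach a straight line whose slope, divided by its intercept, equals $A_d$.

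## References

[1] H. Hinrichsen, Adv. Phys. **49**, 815 (2000).

[2] W. Kinzel, Z. Phys. B **58**, 229 (1985).

[3] I. Jensen, Phys. Rev. Lett. **77**, 4988 (1996); J. Phys. A **38**, 1441 (2005).

[4] F. Vazquez, J. A. Bonachela, C. López and M. A. Muñoz, Phys. Rev. Lett. **106**, 235702 (2011).

[5] T. Vojta and J. A. Hoyos, EPL **112**, 30002 (2015).

[6] H. Barghathi, T. Vojta and J. A. Hoyos, Phys. Rev. E **94**, 022111 (2016).

[7] E. Shmalo, J. H. Pixley, M. Kulkarni, S. Gopalakrishnan and D. A. Huse, arXiv:2606.09297.

[8] H. Kesten, V. Sidoravicius and M. E. Vares, arXiv:1207.3168.

[9] L. Leproult and M. E. Vares, arXiv:2610.18312.

[10] M. Aizenman and C. M. Newman, Commun. Math. Phys. **107**, 611 (1986).

[11] H. Weber and P. Minnhagen, Phys. Rev. B **37**, 5986 (1988).

[12] B. Derrida and M. Retaux, J. Stat. Phys. **156**, 268 (2014).

[13] X. Chen, V. Dagard, B. Derrida and Z. Shi, J. Phys. A **53**, 195202 (2020).

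[14] X. Chen, V. Dagard, B. Derrida, Y. Hu, M. Lifshits and Z. Shi, Ann. Probab. **49**, 637 (2021).

[15] *The decay rate of the sustainability probability of critical Derrida–Retaux systems*, arXiv:2612.25036.

[16] B. Simon, Ann. Math. **150**, 1029 (1999).

[17] R. Durrett, Ann. Probab. **12**, 999 (1984).

[18] D. Richardson, Proc. Cambridge Philos. Soc. **74**, 515 (1973).

[19] N. G. de Bruijn and P. Erdős, Indag. Math. **14**, 152 (1952).
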